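\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\title{Integrability without bounds on degree or genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

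\begin{abstract}
We give an algorithm that decides whether a planar polynomial vector field with algebraic coefficients has a rational, Darboux, Liouvillian or Riccati first integral, and computes one of the simplest possible kind. The new ingredient is a degree bound for the last kind, which is linear in the degree of the vector field and independent of its singularities.
\end{abstract}

\maketitle

\section{Introduction}

The problem of recognizing from its coefficients whether a planar polynomial differential system can be integrated goes back to Darboux \cite{Dar}, Poincar\'e \cite{Poi} and Painlev\'e \cite{Pai}. The simplest first integrals are the rational ones. Next come the Darboux and the Liouvillian ones, obtained by quadratures \cite{Sin}, and then the Riccati ones, which are quotients of solutions of a second order linear equation. By the Galois theory of Malgrange and Casale \cite{Mal,Cas}, the list stops there. These four kinds correspond to a Galois groupoid of transverse dimension $0$, $1$, $2$ and $3$, and otherwise that dimension is infinite.

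First integrals of any of the four kinds can be found once a degree bound is supplied \cite{CC}. The difficulty is to obtain such a bound. Poincar\'e's problem, in its strongest form, asks for one depending only on the degree $d$ of the associated foliation of $\PP^2$. For rational first integrals there is none, even if the analytic types of the singularities are fixed \cite{LN}. This led to algorithms and bounds that use further information, such as the number of dicritical divisors \cite{GM} or the genus \cite{PS}. In particular, Galindo, Monserrat and P\'erez-Callejo \cite{GMP} decide the existence of a polynomial first integral of prescribed genus $g\neq1$ and, apart from one inconclusive case, of a rational one.

Huang, Liu and Zhang \cite{HLZ} have recently removed all these restrictions: rational integrability is decidable over $\Qb$. For foliations without a rational first integral, Cousin, Lins Neto and Pereira \cite{CLP} had already decided Liouvillian integrability, by a bound that depends on the reduction of singularities. These results leave open the Riccati case, and with it the question of whether a given system has a first integral of any of the four kinds.

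\emph{Our \textbf{main results} are Theorem \ref{main} and Algorithm \ref{alg2}. The theorem concerns a foliation of degree $d$ that has a Riccati first integral but no Liouvillian one. It states that the equation defining this first integral has degree at most $7202\,d$, and that the union of all invariant algebraic curves has degree at most $3600(d-1)$. The algorithm receives only the vector field. It decides whether there is a first integral of one of the four kinds, and returns one of the simplest kind available.}

So Poincar\'e's problem has a positive answer in its strongest form for these foliations, and the linear growth is optimal. The new step of the algorithm needs no reduction of singularities and runs in polynomial time (Corollary \ref{poly}). For the rational and Liouvillian steps we use \cite{HLZ} and \cite{CLP}. We obtain no bound for the invariant curves of a foliation having none of the four kinds of first integral.

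Section \ref{prelim} collects the facts we need. The most important is the structure theorem of Loray, Pereira and Touzet \cite{LPT}, based on work of Corlette and Simpson \cite{CS}, which leaves two cases. Section \ref{core} treats them. In the first, the foliation is the pull-back of a Riccati equation. Here we compare canonical degrees, following the idea of \cite{CLP} and the description of Riccati foliations in \cite{Bru}. In the second, the monodromy is arithmetic and acts on a polydisk of unknown dimension. For this case we prove an area inequality, Proposition \ref{area}, whose constant depends neither on the dimension nor on the number field. It is modelled on Shimizu's lemma \cite{Shi} and on the volume estimates of Hwang and To \cite{HT} and Bakker and Tsimerman \cite{BT}. We need a lower bound for the \emph{product} of the areas in the different factors, because the foliation does not control all of them. Section \ref{examples} contains examples.

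\section{Preliminaries}\label{prelim}

\subsection{Foliations}

Let $A,B\in\C[x,y]$ be coprime, with $A\neq0$. The vector field $A\partial_x+B\partial_y$ defines a foliation $\F$ on $\PP^2$. If $d$ is its degree, then $\deg A\le d+1$ and the canonical sheaf of $\F$ is $\mathcal O(d-1)$. We write $v$ for a local generator of $\F$ with isolated zeros.

For an irreducible curve $C\subset\PP^2$, let $\mathfrak o_C$ be its local ring in $\C(x,y)$. If $C$ is invariant, then
\begin{equation}\label{logder}
v(\varphi)/\varphi\in\mathfrak o_C\quad\text{for all }\varphi\in\C(x,y)^*.
\end{equation}
When $\F$ has no rational first integral, it has finitely many invariant irreducible algebraic curves \cite{Jou}. Their union is denoted by $D$.

\subsection{First integrals}

Put $F=B/A$, $\partial=\partial_x+F\partial_y$ and $\omega=dy-F\,dx$. A \emph{first integral} is a non-constant holomorphic germ $h$ with $\partial h=0$. Differentiating in $y$ shows that $W=h_y^k$, $R=h_{yy}/h_y$ and the Schwarzian derivative $S=\{h,y\}=R_y-R^2/2$ satisfy
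\begin{align}
\partial W+kF_yW&=0,\label{eqW}\\
\partial R+F_yR+F_{yy}&=0,\label{eqR}\\
\partial S+2F_yS+F_{yyy}&=0.\label{eqS}
\end{align}

\begin{definition}
The first integral $h$ is \emph{Darboux} if $W$ is rational for some $k\ge1$, \emph{Liouvillian} if $R$ is rational, and \emph{Riccati} if $S$ is rational. We call $\F$ \emph{strictly projective} if it has a Riccati first integral but no Liouvillian one.
\end{definition}

Rational first integrals are Darboux, and each class is contained in the next. Every rational solution of (\ref{eqW}) (with $W\ne0$), (\ref{eqR}) or (\ref{eqS}) comes from a first integral, and to compute the first integral means to compute this solution; see \cite{CC}. By \cite{Sin}, (\ref{eqR}) has a rational solution exactly when there is a first integral in a Liouvillian extension of $\C(x,y)$.

\begin{theorem}\label{known}
Suppose that $A,B\in\Qb[x,y]$.
\begin{itemize}
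\item[(a)] \cite[Theorem 1.1]{HLZ} One can decide whether $\F$ has a rational first integral and, if so, compute a primitive one and its genus.
\item[(b)] \cite[Theorem C and \S1.2]{CLP} If $\F$ has no rational first integral, one can decide whether (\ref{eqR}) has a rational solution and, if so, compute one.
\end{itemize}
\end{theorem}

\subsection{The Riccati system}\label{ricsys}

Let $S$ be a rational solution of (\ref{eqS}). Near a regular point of $\F$ in $\PP^2$, take a submersive first integral $\xi$. By (\ref{eqW}) and (\ref{eqS}), the function $(S-\{\xi,y\})/\xi_y^2$ is constant on the leaves. Hence
\begin{equation}\label{localS}
S=\{\xi,y\}+q(\xi)\,\xi_y^2
\end{equation}
with $q$ meromorphic. The first integrals $h$ with $\{h,y\}=S$ are the solutions of $\{h,\xi\}=q$, and they differ by M\"obius transformations.

A pole of $q$ gives a piece of leaf contained in the poles of $S$, in $A=0$ or in the line at infinity. It therefore lies on an invariant algebraic curve. For such a curve $C$, let $k_C\ge0$ be the order of the pole of $q$. Off these curves $h$ continues analytically, with monodromy in $\mathrm{PGL}_2(\C)$. The functions $u=h_{yy}/h_y$, for the various choices of $h$, are the solutions of the integrable system
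\begin{equation}\label{system}
du=\left(\tfrac12u^2+S\right)\omega-(F_yu+F_{yy})\,dx.
\end{equation}
This system has the same monodromy as $h$, and the foliation it induces on the section $u=\infty$ is $\F$. On a general disc transverse to $C$, it is meromorphically equivalent to the Riccati equation of $\varphi''=-\frac12q\varphi$.

Recall that, if $Q$ has a pole of order $l$, the \emph{slope} of $\varphi''=Q\varphi$ at that point is $\max(0,l/2-1)$. It is unchanged by meromorphic fractional linear changes of the unknown in the associated Riccati equation. It is multiplied by $m$ under a pull-back ramified to order $m$, and it vanishes exactly at regular singularities \cite[Chapter 3]{vdPS}.

\begin{lemma}\label{basic}
Let $\F$ be strictly projective.
\begin{itemize}
\item[(a)] The rational solution $S$ of (\ref{eqS}) is unique, and (\ref{system}) has no algebraic solution.
\item[(b)] The polar divisor of $S$ on $\PP^2$ is at most $2\{A=0\}+\sum_{C\subset D}k_CC$.
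\end{itemize}
\end{lemma}

\begin{proof}
The difference of two solutions of (\ref{eqS}) solves (\ref{eqW}) with $k=2$, so it is zero. An algebraic solution of (\ref{system}) solves (\ref{eqR}), and so does the mean of its conjugates, which is rational. This proves (a).

For (b) we use (\ref{localS}). On $\C^2$, $\xi_y$ is $A$ times a unit, so $A^2\{\xi,y\}$ is holomorphic. The field $\partial_y$ is holomorphic on $\PP^2$ and tangent to the line at infinity. Thus $\xi_y$ and $\{\xi,y\}$ are holomorphic at a general point of that line.
\end{proof}

\subsection{Polydisk groups}

Let $K$ be a totally real field of degree $n$ and $L$ a totally imaginary quadratic extension of $K$. Consider the unitary group of a non-degenerate skew-hermitian form on a projective $\mathcal O_L$-module of rank two. We call its image $\Gamma$ in $\mathrm{PGL}_2(L)$ a \emph{polydisk group}.

Choose embeddings $\sigma_1,\dots,\sigma_n$ of $L$ extending those of $K$. Order them so that $\sigma_j$ embeds $\Gamma$ in $\mathrm{PU}(1,1)=\Aut(\DD)$ for $j\le r$, and in $\mathrm{PU}(2)$ for $j>r$. Here $\DD$ is the unit disc. The quotient $\DD^r/\Gamma$ is quasi-projective. For $\gamma,\gamma'\in\Gamma$, the numbers $(\tr\gamma)^2/\det\gamma$ and $\tr[\gamma,\gamma']$ are well defined and belong to $\mathcal O_K$.

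\begin{theorem}[{\cite[Theorem E]{LPT}}]\label{structure}
An integrable Riccati system with rational coefficients on $\PP^2$ satisfies at least one of the following conditions.
\begin{itemize}
\item[(i)] It has an algebraic solution.
\item[(ii)] After a fractional linear change of the unknown over $\C(x,y)$, it is the pull-back of a Riccati equation on a curve by a rational map.
\item[(iii)] It has regular singularities and Zariski dense monodromy. Moreover, there are a polydisk group $\Gamma$, a dense Zariski open set $U$, a homomorphism $\rho:\pi_1(U)\to\Gamma$ and a $\rho$-equivariant holomorphic map $(f_1,\dots,f_r):\widetilde U\to\DD^r$ inducing an algebraic map $U\to\DD^r/\Gamma$. The monodromy is conjugate to $\sigma\circ\rho$ for an embedding $\sigma:L\to\C$.
\end{itemize}
\end{theorem}

\subsection{Equivariant maps to the disc}\label{disc}

Give $\DD$ the metric of curvature $-1$. Let $Y$ be a compact Riemann surface and $Y^\circ=Y\setminus\{x_1,\dots,x_\delta\}$. Let $f:\widetilde{Y^\circ}\to\DD$ be holomorphic and equivariant for a homomorphism $\pi_1(Y^\circ)\to\Aut(\DD)$. Let $s$ be a coordinate centred at a puncture. By the Schwarz lemma, the local monodromy is not hyperbolic, and on sectors the distance from $f$ to a fixed point of $\DD$ is $O(\log\log|s|^{-1})$. Note that a subharmonic function on $Y^\circ$ with such an upper bound extends to $Y$, and so is constant.

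If $f$ is not constant, then in a suitable disc or upper half plane coordinate
\begin{equation}\label{normal}
f=s^{\theta}\cdot\text{unit}\quad(\theta>0)\qquad\text{or}\qquad f=\tfrac1{2\pi\mathrm i}\log(s\cdot\text{unit}).
\end{equation}
This follows from Riemann's extension theorem, applied to $f$ divided by a power of $s$ or to $e^{2\pi\mathrm if}$. The second form occurs for parabolic monodromy, and then we set $\theta=0$. Let $2\pi\,\mathrm{ar}(f)$ be the area of $Y^\circ$ for the pulled back metric, let $\theta_i$ be the exponent at $x_i$, and define
\[
e(f)=\mathrm{ar}(f)+\sum_{i=1}^\delta\theta_i .
\]
By the Gauss--Bonnet formula, $2g(Y)-2+\delta-e(f)$ is the number of critical points of $f$ on $Y^\circ$. Therefore
\begin{equation}\label{GB}
0<e(f)\le 2g(Y)-2+\delta .
\end{equation}

\begin{lemma}\label{liouville}
Keep the above notation.
\begin{itemize}
\item[(a)] If the monodromy fixes a point of $\PP^1$, then $f$ is constant.
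\item[(b)] Suppose $f$ is not constant. If $\hat f$ is holomorphic, takes values in $\DD$ or in $\PP^1\setminus\overline\DD$, and is equivariant for the same homomorphism, then $\hat f=f$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If the fixed point is not on the unit circle, we may assume that it is $0$. Then $|f|$ is a bounded subharmonic function on $Y^\circ$, hence constant. Otherwise, pass to the upper half plane, so that the monodromy has the form $f\mapsto af+b$. As $a=1$ at the punctures, $\log a$ is a class in $H^1(Y,\R)$. It is given by the periods of a multivalued harmonic function $\eta$ on $Y$. The function $\eta-\log\operatorname{Im}f$ is single valued, subharmonic and of size $O(\log\log|s|^{-1})$. So it is constant, and its Laplacian $|f'|^2/(\operatorname{Im}f)^2$ vanishes.

(b) If $\hat f\ne f$, the function
\[
\log\frac{|f-\hat f|^2}{(1-|f|^2)\,\bigl|1-|\hat f|^2\bigr|}
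\]
is single valued, subharmonic and bounded above by $O(\log\log|s|^{-1})$. So it is constant. But its Laplacian is at least the area form of $f$, a contradiction.
\end{proof}

\section{Riccati first integrals}\label{core}

We now bound the quantity
\[
\Sigma(\F)=\sum_{C\subset D}\max(2,k_C)\deg C
\]
for a strictly projective foliation $\F$. By Lemma \ref{basic}, the system (\ref{system}) satisfies (ii) or (iii) of Theorem \ref{structure}. The main theorem and the algorithms are at the end of the section.

\subsection{Pull-backs of Riccati equations}

\begin{proposition}\label{pullback}
If $\F$ is strictly projective and (ii) holds, then $\Sigma(\F)\le340(d-1)$.
\end{proposition}

\begin{proof}
Since (\ref{system}) has no algebraic solution, the map to the curve is not constant. So the curve is $\PP^1$, and its Riccati equation has no algebraic solution. We can write this equation as $dz/dt=z^2-Q(t)$, the Riccati equation of $\varphi''=Q\varphi$. The map to $\PP^1$ and the section $u=\infty$ give $t,z\in\C(x,y)$ with
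\begin{equation}\label{tz}
v(z)=(z^2-Q(t))\,v(t).
\end{equation}
These two functions are algebraically independent, since otherwise $t$ would be a first integral.

For $b\in\PP^1$, let $l_b$ be the order of the pole of $Q\,dt^2$ at $b$. Let $o_b\le\infty$ be the order of the projective local monodromy. Set
\[
c_b=\begin{cases}1-1/o_b&\text{if }l_b\le2,\\ l_b/2&\text{if }l_b\ge3,\end{cases}
\qquad\chi=\sum_bc_b-2 .
\]

\emph{Step 1: $\chi\ge1/42$.} Each $c_b$ is a sum of numbers of the form $1-1/o$. By Hurwitz's classical estimate, it suffices to show that $\chi>0$. Suppose $\chi\le0$.

If all $l_b\le2$, the monodromy is a quotient of the group of a non-hyperbolic orbifold. It is thus virtually abelian and has a finite orbit on $\PP^1$. As the singularities are regular, this orbit gives an algebraic solution.

Otherwise, put an irregular point at $\infty$. Either $l_\infty=4$ and all other $c_b$ vanish, or $l_\infty=3$ and at most one other $c_b$ is non-zero, say $c_0=1/2$. The substitution $t\mapsto t^2$ reduces the second case to the first. In the first, $Q(\infty)=\lambda^2\ne0$, and there is a solution $\varphi\sim t^ae^{-\lambda t}$ on $|\arg\lambda t|\le5\pi/4$ \cite[Chapter 7]{Olv}. The function $\varphi'/\varphi$ is single valued, meromorphic on $\C$ and bounded near $\infty$. So it is rational, again a contradiction.

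\emph{Step 2: invariant curves.} Let $C\subset D$ and $a=v(t)$. By (\ref{tz}), the divergence of $v$ with respect to $dt\wedge dz$ is $v(a)/a+2za$. By (\ref{logder}), the divergence with respect to any non-zero rational $2$-form lies in $\mathfrak o_C$. Hence
\begin{equation}\label{integral}
za\in\mathfrak o_C\qquad\text{and}\qquad Q(t)a^2=(za)^2-za\,\frac{v(z)}z\in\mathfrak o_C .
\end{equation}
If $t$ were not constant on $C$, then $a$ would be a unit of $\mathfrak o_C$, and $z|_C$ would be an algebraic solution. So $C$ lies in a fibre of $t$.

\emph{Step 3: components of fibres.} Let $C$ be any component of the fibre over $b$, with multiplicity $m$. After a M\"obius change of $t$ and the corresponding change of $z$, we have $b=0$. We claim that
\begin{equation}\label{order}
\ord_Cv(t)\ge mc_b,\qquad\text{and}\qquad\ord_Cv(t)\ge m\ \text{ if }C\subset D.
\end{equation}
For $C\subset D$, this follows from (\ref{logder}) and (\ref{integral}).

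If $C$ is not invariant, then $\ord_Cv(t)=m-1$. The leaves crossing $C$ give infinitely many solutions of the Riccati equation that are meromorphic in $t^{1/m}$. For three of them, $w=(z_2-z_3)/(z_3-z_1)$ is a quotient of independent solutions of $\varphi''=Q\varphi$. Thus $o_b$ divides $m$, and $Q=-\frac12\{w,t\}$ has at most a double pole. It follows that $m-1\ge mc_b$.

\emph{Step 4: degrees.} Let $\nu$ be the degree of $t$. Let $\delta_0$ be the total degree of the invariant curves over points with $c_b=0$. Contracting $dt$ with $v$ gives a non-zero section of $\mathcal O(2\nu+d-1)$. So (\ref{order}) yields
\[
\chi\nu+\delta_0\le d-1 .
\]
For an invariant curve $C$ of multiplicity $m$ over $b$, comparing slopes gives $\max(2,k_C)-2=m(\max(2,l_b)-2)$. Moreover, $\max(2,l_b)\le4c_b$ when $c_b>0$. Therefore
\[
\Sigma(\F)\le2\delta_0+4(\chi+2)\nu\le2\delta_0+340\,\chi\nu\le340(d-1).\qedhere
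\]
\end{proof}

\subsection{An area inequality for polydisk groups}

This subsection does not involve foliations. Let $Y^\circ=Y\setminus\{x_1,\dots,x_\delta\}$ be as in Subsection \ref{disc}, and let $\Gamma$ be a polydisk group with $r\ge1$. Let $f=(f_1,\dots,f_r):\widetilde{Y^\circ}\to\DD^r$ be holomorphic and equivariant for a homomorphism $\pi_1(Y^\circ)\to\Gamma$ with image $G$. Assume that no $f_j$ is constant, and write $\theta_{ij}$ for the exponent of $f_j$ at $x_i$.

By Kronecker's theorem, each local monodromy has finite order or is unipotent. Let $\gamma\ne1$ be an element of $\Gamma$ of one of these types. We attach to it a fixed point $o(\gamma)\in\overline\DD{}^r$, a function $\eta_j$ on each factor of $\DD^r$, and a convex decreasing function $\psi$ on $(0,\infty)$.
\begin{itemize}
\item If $\gamma$ has finite order, use disc coordinates $z_j$ centred at its fixed point $o(\gamma)$. Put $\eta_j=-\log|z_j|$ and $\psi(\eta)=-\log(1-e^{-2\eta})$. Then $-\psi'=2(e^\psi-1)$.
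\item If $\gamma$ is unipotent, use half plane coordinates in which it acts by $z_j\mapsto z_j\pm1$, so that $o(\gamma)=(\infty,\dots,\infty)$. Put $\eta_j=2\pi\operatorname{Im}z_j$ and $\psi(\eta)=-\log(2\eta)$. Then $-\psi'=2e^\psi$.
\end{itemize}
In both cases $\psi(\eta_j)$ is $1$-Lipschitz for the hyperbolic metric, and its Laplacian is the area form. If $\gamma$ is the local monodromy at $x_i$, then (\ref{normal}) gives
\begin{equation}\label{beta}
\eta_j\circ f_j=\beta_{ij}\log|s|^{-1}+O(1),\qquad -\beta_{ij}\psi'=2(\beta_{ij}e^\psi-\theta_{ij}),
\end{equation}
where $\beta_{ij}=\theta_{ij}$ in the first case and $\beta_{ij}=1$ in the second.

Call $\gamma\neq 1$ \emph{deep} if it is unipotent, or if $r<n$ and it has finite order greater than $60$. Since $\mathrm{PU}(2)$ has no non-trivial unipotent elements, these two types never occur in the same group.

\begin{lemma}\label{regions}
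There are real numbers $T_\gamma$, defined for deep $\gamma$ and invariant under conjugation, with the following properties.
\begin{itemize}
\item[(a)] The sets $V_\gamma=\{\sum_{j\le r}\psi(\eta_j)<T_\gamma\}\subset\DD^r$ satisfy $V_\gamma\cap V_{\gamma'}=\emptyset$ whenever $o(\gamma)\ne o(\gamma')$.
\item[(b)] If the local monodromy $\gamma$ at $x_i$ is deep, then $e^{T_\gamma}\prod_j\beta_{ij}\ge44^{-r}$.
\item[(c)] If it is not deep, then $\prod_j\theta_{ij}\ge60^{-r}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Unipotent elements.} Here $r=n$. Take $T_\gamma=-r\log4\pi$. Then (b) holds and $V_\gamma=\{\prod_j\operatorname{Im}z_j>1\}$. If $o(\gamma')\ne o(\gamma)$, the algebraic integer $\tr[\gamma,\gamma']-2$ is not zero. After real translations,
\[
\sigma_j(\gamma')=\begin{pmatrix}1&0\\c_j&1\end{pmatrix},\qquad c_j^2=\sigma_j(\tr[\gamma,\gamma']-2).
\]
So $\prod_j|c_j|\ge1$. The coordinates $z'_j$ attached to $\gamma'$ satisfy $\operatorname{Im}z_j\operatorname{Im}z_j'\le1/|c_j|$, which proves (a).

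\emph{Elements of finite order $m>1$.} Let $\zeta_j$ be the ratio of the eigenvalues of $\sigma_j(\gamma)$. Put $\kappa_j=|1-\zeta_j|$ and $N_\gamma=\prod_{j\le n}\kappa_j$. The $\kappa_j^2$ are the conjugates of a non-zero element of $\mathcal O_K$, so $N_\gamma\ge1$. For a local monodromy we have
\[
\theta_{ij}\ge1/m\qquad\text{and}\qquad2\pi\theta_{ij}\ge\kappa_j .
\]
This proves (c) when $1<m\le60$ or $r=n$. For trivial monodromy, (c) holds because $\theta_{ij}\ge1$.

For deep $\gamma$, put $e^{T_\gamma}=2^{n/2}8^{-r/2}/N_\gamma$. Suppose $o(\gamma)\neq o(\gamma')$, and let $\varrho_j$ be the distance between their $j$th coordinates. Diagonalizing $\sigma_j(\gamma)$, one finds
\[
|\sigma_j(\tr[\gamma,\gamma']-2)|^{1/2}\ \begin{cases}=\frac12\kappa_j\kappa_j'\sinh\varrho_j&\text{if }j\le r,\\[2pt]\le\frac12\kappa_j\kappa_j'&\text{if }j>r.\end{cases}
\]
Some $\varrho_j$ is positive, so this algebraic integer is not zero. Taking its norm gives
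\[
1\le2^{-n}N_\gamma N_{\gamma'}\prod_{j\le r}\sinh\varrho_j .
\]
A point at distance $\varrho$ from the centre of the $j$th disc has $e^\varrho\le4\cosh^2(\varrho/2)=4e^{\psi(\eta_j)}$. By the triangle inequality, a common point of $V_\gamma$ and $V_{\gamma'}$ would give
\[
\prod_{j\le r}\sinh\varrho_j<8^re^{T_\gamma+T_{\gamma'}}=2^n/(N_\gamma N_{\gamma'}).
\]
This contradiction proves (a).

It remains to prove (b). Let $\Phi_m$ be the $m$th cyclotomic polynomial and $\phi(m)$ its degree. Since $\frac1{12}+\frac12\kappa_j^2=\frac34|1-\frac23\zeta_j|^2$,
\[
\prod_{j>r}\frac{\kappa_j^2}2\le12^r\prod_{j\le n}\Bigl(\frac1{12}+\frac{\kappa_j^2}2\Bigr)=12^r\Bigl(\tfrac34\,\Phi_m(\tfrac23)^{2/\phi(m)}\Bigr)^n\le12^r.
\]
For the last step we used $\Phi_m(\frac23)\le\prod_{k\ge1}(1-(\frac23)^k)^{-1}<15<(\frac43)^{10}$, and $\phi(m)\ge20$ for $m>60$. Consequently
\[
e^{T_\gamma}\prod_{j\le r}\theta_{ij}\ge(4\pi)^{-r}\Bigl(\prod_{j>r}\frac{\kappa_j^2}2\Bigr)^{-1/2}\ge(4\pi\sqrt{12})^{-r}\ge44^{-r}.\qedhere
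\]
\end{proof}

\begin{proposition}\label{area}
With the above notation, $\displaystyle\prod_{j=1}^re(f_j)\ge\Bigl(\frac{\delta}{60}\Bigr)^r$.
\end{proposition}

\begin{proof}
Fix weights $a_1,\dots,a_r>0$. Let $\Omega$ be the sum of the area forms of the $f_j$ with these weights, and put
\[
\mu_i=\frac r{60}\Bigl(\prod_ja_j\Bigr)^{1/r}-\sum_ja_j\theta_{ij}.
\]
We will construct a function $w\le0$ on $Y^\circ$ with $\Delta w\ge-\Omega$ and a logarithmic pole of mass at least $\mu_i$ at each $x_i$.

Consider the $G$-conjugates $\gamma$ of the deep local monodromies. For each of their fixed points $o$, let $V_o$ be the union of the $V_\gamma$ with $o(\gamma)=o$. The sets $V_o$ are pairwise disjoint and are permuted by $G$. The functions $\sum_j\psi(\eta_j)$ attached to the same $o$ differ by constants. So, in the coordinates attached to any such $\gamma$,
\[
V_o=\Bigl\{\sum_j\psi(\eta_j)<T_o\Bigr\},\qquad T_o\ge T_\gamma .
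\]
The number $T_o$ is finite. For elements of finite order this is clear. In the unipotent case, $G$ does not fix $o$ by Lemma \ref{liouville}(a), so $V_o$ is disjoint from one of its translates.

Put $\varepsilon=\log(60/44)$. Let $\Psi(\eta)=\sum_ja_j\psi(\eta_j)$, a convex function on $(0,\infty)^r$. Let $\Psi^*$ be the supremum of the affine functions $\Lambda_p$ tangent to $\Psi$ at the points $p$ with
\begin{equation}\label{admissible}
\sum_j\psi(p_j)\ge T_o-r\varepsilon .
\end{equation}
Then $\Psi^*$ is convex, $\Psi^*\le\Psi$, and equality holds at these points. Regard $w_o=\Psi^*-\Psi$ as a function on $\DD^r$, equal to zero outside $V'_o=\{\sum_j\psi(\eta_j)<T_o-r\varepsilon\}$. It depends only on $o$, $V_o$ and the weights.

By the Lipschitz property, each point of $\DD^r$ has a neighbourhood meeting at most one $V_o'$. Hence $w=\sum_ow_o\circ f$ locally reduces to a single term, and it descends to $Y^\circ$. Moreover, $\Psi^*\circ f$ is a convex function of the harmonic functions $\eta_j\circ f_j$, so it is subharmonic. It extends across the discrete set where some $\eta_j\circ f_j$ is infinite, because it is at most $\Psi\circ f$. Since $\Delta(\Psi\circ f)=\Omega$, we get $\Delta w\ge-\Omega$ on $Y^\circ$.

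Near each $x_i$, the form $\Omega$ has a potential that is bounded above and of size $O(\log\log|s|^{-1})$. As $w\le0$, it extends to $Y$, and $\frac1{2\pi}\Delta w$ has a point mass $\lambda_i\ge0$ at $x_i$. We claim that $\lambda_i\ge\mu_i$.

If the local monodromy is not deep, then $\mu_i\le0$ by Lemma \ref{regions}(c) and the inequality of arithmetic and geometric means. Suppose it is deep, with fixed point $o$, and write $\beta=(\beta_{ij})_j$. For $p$ satisfying (\ref{admissible}), formula (\ref{beta}) and Lemma \ref{regions}(b) give
\[
-\sum_ja_j\beta_{ij}\psi'(p_j)\ge2r\Bigl(\prod_ja_j\beta_{ij}\Bigr)^{1/r}e^{T_o/r-\varepsilon}-2\sum_ja_j\theta_{ij}\ge2\mu_i .
\]
So $\Lambda_p(\eta^0+\tau\beta)\le\Psi(\eta^0)-2\mu_i\tau$ for any $\eta^0\in(0,\infty)^r$ and $\tau\ge0$. Since $\Psi^*$ is non-increasing in each variable, (\ref{beta}) yields
\[
w+\Psi\circ f\le\Psi^*\circ f\le2\mu_i\log|s|+O(1).
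\]
Thus $\lambda_i\ge\max(0,2\mu_i)\ge\mu_i$, as claimed.

The total mass of $\Delta w$ on $Y$ is zero. Therefore $\sum_ja_j\,\mathrm{ar}(f_j)\ge\sum_i\mu_i$, that is,
\[
\sum_ja_je(f_j)\ge\frac{r\delta}{60}\Bigl(\prod_ja_j\Bigr)^{1/r}.
\]
Taking $a_j=1/e(f_j)$ finishes the proof.
\end{proof}

\subsection{Foliations with polydisk monodromy}

In this subsection $\F$ is strictly projective and (\ref{system}) satisfies (iii) of Theorem \ref{structure}. The singularities are regular, so $k_C\le2$ for all $C$ and $\Sigma(\F)=2\deg D$.

The monodromy of $h$, and hence $\rho$, factors through $\pi_1(\PP^2\setminus D)$. Since the $f_j$ are bounded, we may take $U=\PP^2\setminus D$. The representations $\rho_j=\sigma_j\circ\rho$ are Galois conjugates of the monodromy, so they are Zariski dense. In particular, $r\ge1$ and no $f_j$ is constant.

\begin{lemma}\label{along}
Near a general point of a curve $C\subset D$, with local equation $s=0$, each $f_j$ has one of the forms (\ref{normal}), the unit being now a function of two variables.
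\end{lemma}

\begin{proof}
If the monodromy around $C$ is not trivial, the proof of (\ref{normal}) applies. Suppose it is trivial, and let $C^\circ$ be $C$ minus the singular points of $\F$. Then $\rho$ and $f_j$ extend across $C^\circ$, and we must show that $f_j$ is constant along $C^\circ$.

As $k_C\le2$ and the local monodromy is trivial, $h$ extends across $C^\circ$ as a meromorphic function of $\xi$. It is constant along each lift of $C^\circ$. So the monodromy of $\pi_1(C^\circ)$ fixes a point of $\PP^1$. The same is true for its Galois conjugates $\rho_j$, and Lemma \ref{liouville}(a) applies.
\end{proof}

\begin{lemma}\label{half}
The set $J=\{j\le r\mid v(f_j)=0\}$ has at most $r/2$ elements.
\end{lemma}

\begin{proof}
Let $K_0\subset K$ be generated by the values of $\tr^2/\det$ on the image of $\rho$, and put $k=[K:K_0]$. The adjoint representation of $\rho_j$ is irreducible, with character $\sigma_j(\tr^2/\det)-1$. Hence $\rho_j$ and $\rho_{j'}$ are conjugate in $\mathrm{PGL}_2(\C)=\mathrm{SO}_3(\C)$ if and only if $\sigma_j=\sigma_{j'}$ on $K_0$. This divides $\{1,\dots,n\}$ into classes of $k$ elements. As $\rho_j$ is unbounded exactly when $j\le r$, the set $\{1,\dots,r\}$ is a union of classes.

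Suppose $j\in J$. The function $\{f_j,y\}$ is single valued, and it is rational by Lemma \ref{along}. It solves (\ref{eqS}), so it equals $S$ by Lemma \ref{basic}. Thus $\rho_j$ is conjugate to the monodromy of $h$, and $J$ lies in a single class.

Let $j'$ be in this class, and let $M$ be the M\"obius transformation conjugating $\rho_{j'}$ to $\rho_j$. A Zariski dense group preserves at most one circle, so $M$ preserves the unit circle. Lemma \ref{liouville}(b), applied on general lines, gives $M\circ f_{j'}=f_j$. So $J$ is a whole class.

Finally, $J\ne\{1,\dots,r\}$. Otherwise the non-constant algebraic map $U\to\DD^r/\Gamma$ would be constant on the leaves, and $\F$ would have a rational first integral. Hence $r\ge2k=2\,\#J$.
\end{proof}

\begin{proposition}\label{modular}
Under the assumptions of this subsection, $\deg D\le3600(d-1)$.
\end{proposition}

\begin{proof}
Let $Y$ be a general line. It meets $D$ transversally at $\delta=\deg D$ general points $x_i$. Put $e_j=e(f_j|_{Y^\circ})$. By (\ref{GB}), $e_j\le\delta$ for all $j$.

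For $j\notin J$, consider on $Y$ the locally defined functions
\[
\log\frac{|v(f_j)|}{1-|f_j|^2}.
\]
They do not depend on the branch of $f_j$. On $Y^\circ$ they are subharmonic, with Laplacian at least the area form of $f_j$. Near $x_i$, the function $v(s)/s$ is holomorphic, because $D$ is invariant. So, by Lemma \ref{along}, they are at most $\theta_{ij}\log|s|+O(1)$. They therefore extend across $x_i$, with Riesz mass at least $\theta_{ij}$ there. The local generators $v$ differ by the transition functions of $\mathcal O(d-1)$, so the total Riesz mass on $Y$ is $d-1$. We conclude that $e_j\le d-1$.

Proposition \ref{area} now gives $(\delta/60)^r\le\delta^{\#J}(d-1)^{r-\#J}$. By Lemma \ref{half},
\[
\delta\le60^{\,r/(r-\#J)}(d-1)\le3600(d-1).\qedhere
\]
\end{proof}

\subsection{An algorithm for integrability}

\begin{theorem}\label{main}
Let $\F$ be a foliation of degree $d$ on the complex projective plane that has a Riccati first integral $h$ but no Liouvillian one. Then:
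\begin{itemize}
\item[(a)] The union $D$ of its invariant algebraic curves has degree at most $3600(d-1)$.
\item[(b)] $\sum_{C\subset D}k_C\deg C\le7200(d-1)$.
\item[(c)] The rational function $S=\{h,y\}$ has degree at most $7202\,d$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{basic}(a), Theorem \ref{structure} and Propositions \ref{pullback} and \ref{modular}, we have $\Sigma(\F)\le7200(d-1)$. This gives (a) and (b). Part (c) follows from (b), Lemma \ref{basic}(b) and $\deg A\le d+1$.
\end{proof}

The next algorithm turns this bound into a linear system, by means of the extactic polynomials of \cite{Per}.

\begin{algorithm}\label{alg1}
$ $

\textbf{Input:} Coprime polynomials $A,B\in\Qb[x,y]$ such that $\F$ has no Liouvillian first integral.

\textbf{Output:} The rational solution of (\ref{eqS}) if there is one, and ``none'' otherwise.
\begin{enumerate}
\item Put $N=3600(d-1)$ and $v=A\partial_x+B\partial_y$. Let $m_1,\dots,m_l$ be the monomials of degree at most $N$. Compute $E=\det\bigl(v^{i-1}(m_j)\bigr)_{1\le i,j\le l}$.
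\item Put $P_0=A^2E^{2N}$. Substitute $S=P/P_0$ in (\ref{eqS}), where $P$ is an unknown polynomial of degree at most $\deg P_0+2N$.
\item If the resulting linear system has a solution, return $S$. Otherwise return ``none''.
\end{enumerate}
\end{algorithm}

\begin{proof}[Justification of Algorithm \ref{alg1}]
The field of constants of $v$ in $\C(x,y)$ is $\C$, so the Wronskian $E$ is not zero. The equation of an invariant affine curve of degree at most $N$ divides $E$, as one sees by including it in the basis. If $S$ exists, Theorem \ref{main} and Lemma \ref{basic}(b) show that $P_0S$ is a polynomial of degree at most $\deg P_0+2N$. Finally, a linear system over $\Qb$ that is solvable over $\C$ is solvable over $\Qb$.
\end{proof}

\begin{algorithm}\label{alg2}
$ $

\textbf{Input:} Coprime polynomials $A,B\in\Qb[x,y]$, with $A\ne0$.

\textbf{Output:} A first integral of the first kind that exists in the list: polynomial, rational, Darboux, Liouvillian, Riccati. If there is no such first integral, ``none''.
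\begin{enumerate}
\item Apply Theorem \ref{known}(a). If it gives a primitive first integral $P_1/P_2$, return it with its genus, after changing the basis of $\langle P_1,P_2\rangle$ so that $P_2=1$ if this is possible.
\item Apply Theorem \ref{known}(b). If it gives a solution $R$, put $\vartheta=R\,\omega-F_y\,dx$ and proceed as follows.
\begin{itemize}
\item[(2.1)] If $\vartheta=dW/(kW)$ for some rational $W$ and $k\ge1$, return the Darboux first integral given by $W$ and $k$.
\item[(2.2)] If $dZ+Z\vartheta=\omega$ has a rational solution $Z$, return the Darboux first integral given by $W=1/Z$ and $k=1$.
\item[(2.3)] Return the Liouvillian first integral given by $R$.
\end{itemize}
\item Return the output of Algorithm \ref{alg1}.
\end{enumerate}
\end{algorithm}

\begin{proof}[Justification of Algorithm \ref{alg2}]
Every rational first integral is a rational function of $P_1/P_2$. So there is a polynomial one exactly when $1\in\langle P_1,P_2\rangle$.

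In Step (2), the form $\vartheta=d\log h_y$ is closed. Condition (2.1) says that it has only simple poles on $\PP^2$, with rational residues. Condition (2.2) asks for a rational solution of an integrable linear system, and is decidable by \cite{BCEW}. Contracting either equation with $\partial$ gives (\ref{eqW}).

Conversely, let $W\neq0$ solve (\ref{eqW}). Then $R'=W_y/(kW)$ solves (\ref{eqR}). If $R'=R$, then (2.1) holds. Otherwise $\mu=R-R'$ solves (\ref{eqW}) with $k=1$. As there is no rational first integral, $\mu^k/W$ is constant. Hence $\vartheta=d\mu/\mu+\mu\,\omega$, and (2.2) holds with $Z=1/\mu$.

Step (3) is reached only if there is no Liouvillian first integral, so Algorithm \ref{alg1} applies.
\end{proof}

\begin{corollary}\label{poly}
For vector fields with integer coefficients and no Liouvillian first integral, the existence of a Riccati first integral is decided, and $S$ is computed, in time polynomial in $d$ and in the bit size of the coefficients.
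\end{corollary}

\begin{proof}
In Algorithm \ref{alg1} we have $l=O(d^2)$. The entries $v^{i-1}(m_j)$ are polynomials in two variables whose degrees and bit sizes are polynomially bounded. So $E$ and $P_0$ can be computed in polynomial time by interpolation, and the linear system has polynomial size.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
The linear growth in Theorem \ref{main} cannot be improved, although we have not tried to optimize the constants. Let $\Pi(x)$ have $k\ge1$ roots, all simple, and consider
\[
\Pi\,\partial_x+\bigl(\Pi\,(y^2-x)-1\bigr)\partial_y .
\]
Here $d=k+2$ and $F=y^2-x-1/\Pi$, so $S=0$ solves (\ref{eqS}).

The monodromy of $y'=F$ at a root of $\Pi$ is unipotent and non-trivial. An algebraic solution would therefore be rational. This is impossible, because it would grow like $\pm\sqrt x$ at infinity. Hence a rational solution of (\ref{eqR}), which reads $\partial R+2yR+2=0$, would be a polynomial in $y$. Its leading term shows that there is none.

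So $\F$ is strictly projective. It has $d-1$ invariant lines, counting the line at infinity. After a general linear change of coordinates, (\ref{localS}) shows that $S$ has poles along the $d-2$ affine ones.
\end{example}

\begin{example}
Let $A=x^2-y$ and $B=1$, so that $d=2$. This is the Riccati equation of Airy's equation $\varphi''(y)=y\varphi(y)$, and it has no Liouvillian first integral. Algorithm \ref{alg2} reaches Step (3) and returns
\[
S=-2y-\frac{2x}{x^2-y}-\frac3{2(x^2-y)^2}.
\]
The corresponding first integral is $h=(\varphi_1'+x\varphi_1)/(\varphi_2'+x\varphi_2)$, for two independent Airy functions $\varphi_1,\varphi_2$. Like the previous example, this one falls under Proposition \ref{pullback}. The case of Proposition \ref{modular} also occurs, as the Hilbert modular foliations of the plane in \cite{MP} show.
\end{example}

\begin{example}
Theorem \ref{main}(a) fails if Liouvillian first integrals are allowed. For coprime positive integers $p$ and $q$, the field $qx\partial_x+py\partial_y$ leaves the curve $y^q=x^p$ invariant. There are also quadratic systems with a Liouvillian first integral, no rational one, and invariant irreducible curves of arbitrarily large degree; see \cite{CL} and \cite[\S1.2]{CLP}.
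\end{example}

\begin{thebibliography}{99}

\bibitem{BT} B. Bakker and J. Tsimerman, The geometric torsion conjecture for abelian varieties with real multiplication, \emph{J. Differential Geom.} 109 (2018).

\bibitem{BCEW} M. Barkatou, T. Cluzeau, C. El Bacha and J.-A. Weil, Computing closed form solutions of integrable connections, \emph{Proceedings of ISSAC 2012}.

\bibitem{Bru} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{Cas} G. Casale, Feuilletages singuliers de codimension un, groupo\"ide de Galois et int\'egrales premi\`eres, \emph{Ann. Inst. Fourier} 56 (2006).

\bibitem{CC} G. Ch\`eze and T. Combot, Symbolic computations of first integrals for polynomial vector fields, \emph{Found. Comput. Math.} 20 (2020).

\bibitem{CL} C. Christopher and J. Llibre, A family of quadratic polynomial differential systems with invariant algebraic curves of arbitrarily high degree without rational first integrals, \emph{Proc. Amer. Math. Soc.} 130 (2002).

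\bibitem{CS} K. Corlette and C. Simpson, On the classification of rank-two representations of quasiprojective fundamental groups, \emph{Compos. Math.} 144 (2008).

\bibitem{CLP} G. Cousin, A. Lins Neto and J. V. Pereira, Toward effective Liouvillian integration, arXiv:1604.05276.

\bibitem{Dar} G. Darboux, M\'emoire sur les \'equations diff\'erentielles alg\'ebriques du premier ordre et du premier degr\'e, \emph{Bull. Sci. Math.} (2) 2 (1878).

\bibitem{GM} C. Galindo and F. Monserrat, The Poincar\'e problem, algebraic integrability and dicritical divisors, \emph{J. Differential Equations} 256 (2014).

\bibitem{GMP} C. Galindo, F. Monserrat and E. P\'erez-Callejo, Algebraic integrability with bounded genus, arXiv:2401.09397.

\bibitem{HLZ} B. Huang, K. Liu and L. Zhang, The Poincar\'e problem for rational first integrals, arXiv:2612.32200.

\bibitem{HT} J.-M. Hwang and W.-K. To, Volumes of complex analytic subvarieties of Hermitian symmetric spaces, \emph{Amer. J. Math.} 124 (2002).

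\bibitem{Jou} J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem{LN} A. Lins Neto, Some examples for the Poincar\'e and Painlev\'e problems, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} (4) 35 (2002).

\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet, Representations of quasi-projective groups, flat connections and transversely projective foliations, \emph{J. \'Ec. polytech. Math.} 3 (2016); arXiv:1402.1382.

\bibitem{Mal} B. Malgrange, On nonlinear differential Galois theory, \emph{Chinese Ann. Math. Ser. B} 23 (2002).

\bibitem{MP} L. G. Mendes and J. V. Pereira, Hilbert modular foliations on the projective plane, \emph{Comment. Math. Helv.} 80 (2005).

\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.

\bibitem{Pai} P. Painlev\'e, \emph{Le\c cons sur la th\'eorie analytique des \'equations diff\'erentielles}, Hermann, 1897.

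\bibitem{Per} J. V. Pereira, Vector fields, invariant varieties and linear systems, \emph{Ann. Inst. Fourier} 51 (2001).

\bibitem{PS} J. V. Pereira and R. Svaldi, Effective algebraic integration in bounded genus, \emph{Algebr. Geom.} 6 (2019).

\bibitem{Poi} H. Poincar\'e, Sur l'int\'egration alg\'ebrique des \'equations diff\'erentielles du premier ordre et du premier degr\'e, \emph{Rend. Circ. Mat. Palermo} 5 (1891).

\bibitem{vdPS} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem{Shi} H. Shimizu, On discontinuous groups operating on the product of the upper half planes, \emph{Ann. of Math.} 77 (1963).

\bibitem{Sin} M. F. Singer, Liouvillian first integrals of differential equations, \emph{Trans. Amer. Math. Soc.} 333 (1992).

\end{thebibliography}

\end{document}
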